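# On the characters of the quantum Teichmüller theory and the geometry of mapping tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mapping class group representations associated with the modular double of $\mathcal U_q(\mathfrak{sl}(2,\mathbb R))$ have a finite character on every pseudo-Anosov class. This holds for surfaces with holes and for closed surfaces of genus at least three, and it assigns a finite amplitude to the hyperbolic mapping torus. The character is a sum over a discrete set of resonances, which govern the asymptotics of the matrix elements. If the mapping torus has a geometric layered triangulation, we determine the classical limit of each resonance in terms of the hyperbolic structure.

## 1 Introduction

The modular double of $\mathcal U_q(\mathfrak{sl}(2,\mathbb R))$ and the quantum Teichmüller theory [CF, Ka1] have the same fusion and braiding operations [NT]. They give projective unitary representations $\varphi\mapsto\mathsf U(\varphi)$ of mapping class groups, including those of closed surfaces [T05, TV]. For a compact quantum group one would now take the trace of $\mathsf U(\varphi)$ and obtain an invariant of the mapping torus $M_\varphi$. Here the Hilbert spaces have infinite dimension, and a unitary operator has no trace.

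There are nevertheless reasons to expect a trace when $M_\varphi$ is hyperbolic, that is, when $\varphi$ is pseudo-Anosov. Formal traces were related to hyperbolic volumes in [TY, DG, NTY]. The proposal for three-dimensional gravity in [CEZ] rests on the expectation that such amplitudes are finite on hyperbolic manifolds. Andersen and Kashaev [AK] obtained convergent integrals by attaching positive angles to an ideal triangulation, and volume asymptotics have been proved for integrals of this kind [BW, LMSWY, Wo]. These constructions need ideal triangulations with angles, so they do not cover closed mapping tori. On the spectral side, the operators which have been analysed are the Dehn twists [Ka2].

We show here that the trace exists for every pseudo-Anosov class. It is an absolutely convergent integral over coherent states, and it is independent of the triangulation or pants decomposition used to write it down (Theorem 1). The reason is that $\mathsf U(\varphi)$ becomes trace class after a change of norm. Its eigenvalues in the new norm will be called resonances. For surfaces with holes they are exponentially small in $1/b^2$ (Theorem 2). If $M_\varphi$ has a geometric layered triangulation, their moduli behave as
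$$e^{-\mathrm{Vol}(M_\varphi)/2\pi b^2}\prod_i|\mu_i|^{\,n_i+\frac12},\qquad n_i\in\mathbb Z_{\ge0},$$
where $\mu_i$ are the contracting multipliers of $\varphi$ at the fixed point given by the hyperbolic structure (Theorem 3).

The main observation is that $\mathsf U(\varphi)$ moves coherent states along the classical action of $\varphi$, with exponentially small tails, and that a pseudo-Anosov class has no bounded orbit. For closed surfaces the first statement is derived from the factorization of the Clebsch–Gordan maps in [NT]. The use of escape functions and weighted norms comes from the theory of Ruelle resonances [BT, FRS]. Estimates for coherent-state matrix elements of a similar kind appear in [CNR]. The complex shifts in Section 7 are a version of the charges of [AK].

Some questions remain open. The volume formula is proved only under the hypothesis of Theorem 3. Outside that case we do not show that the set of resonances is nonempty. We also do not compare different fibrations of the same manifold.

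## 2 Some notations and conventions

Let $0<b\le1$, $\hbar=2\pi b^2$, $Q=b+b^{-1}$ and $c_b=iQ/2$. We use the function
$$\log e_b(z)=\frac14\int_{\mathbb R+i0}\frac{dw}{w}\,\frac{e^{-2izw}}{\sinh(bw)\sinh(w/b)} .$$
It is meromorphic, and its pole closest to the real axis is a simple pole at $c_b$. It tends to $1$ as $\operatorname{Re}z\to-\infty$ in horizontal strips, and $e_b(z)e_b(-z)=e_b(0)^2e^{\pi iz^2}$. Put
$$\Phi(u)=e_b(u/2\pi b),\qquad H(u)=-\mathrm{Li}_2(-e^u),\qquad H'(u)=\log(1+e^u).$$

**Lemma 1.** *For each $\theta<\pi$ we have $\log\Phi(u)=\frac i\hbar H(u)+O(\hbar)$, uniformly for $|\operatorname{Im}u|\le\theta$ and $0<b\le1$.*

A proof of this standard estimate is included in Appendix A.1.

On $L^2(\mathbb R^d)$ let $\mathsf z=(\mathsf q,\mathsf p)$ with $[\mathsf q_j,\mathsf p_k]=i\hbar\delta_{jk}$. For $z=(q,p)$ put $\omega(z,z')=p\cdot q'-q\cdot p'$ and $\mathsf W(z)=e^{i\omega(z,\mathsf z)/\hbar}$. Then
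$$\mathsf W(z)\mathsf W(z')=e^{i\omega(z,z')/2\hbar}\,\mathsf W(z+z').\tag{2.1}$$
For an affine function $y$ we write $\mathsf y=y(\mathsf z)$, and we define the vector $v_y$ by $y(z)-y(0)=\omega(v_y,z)$. We call *metaplectic* the unitary operators which implement affine symplectic maps.

The coherent states are $g_z=\mathsf W(z)g_0$, where $g_0(q)=(\pi\hbar)^{-d/4}e^{-q^2/2\hbar}$. With $dz$ denoting Lebesgue measure divided by $(2\pi\hbar)^d$,
$$\int|g_z\rangle\langle g_z|\,dz=1,\qquad|\langle g_w,g_z\rangle|=e^{-|w-z|^2/4\hbar}.\tag{2.2}$$
We call $\langle g_w,\mathsf Vg_z\rangle$ the *kernel* of $\mathsf V$. Positive constants $C,c,\delta$ may change from line to line.

## 3 Quantum Teichmüller theory

This section collects the known results that will be used. Throughout, $2d>0$ is the dimension of the Teichmüller space.

### 3.1 Surfaces with holes

An ideal triangulation $\tau$ gives shear coordinates $x_e$ with constant brackets $\{x_e,x_f\}=\epsilon_{ef}$ [F, FG]. The signed lengths $l$ of the holes are linear functions of $x$. We fix them, with $l=0$ corresponding to punctures, and consider mapping classes which preserve them. The Teichmüller space is then an affine symplectic space, which we identify with $\mathbb R^{2d}$.

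A mapping class acts by a sequence of mutations followed by a permutation. The mutation at $e$ is
$$x'_e=-x_e,\qquad x'_f=x_f+\epsilon_{ef}H'(x_e)+\max(\epsilon_{fe},0)\,x_e .\tag{3.1}$$
Moving all linear parts to the left, we can write the classical map and its quantization [CF, FG] as
$$\varphi=A\circ\Psi_{y_N}\circ\dots\circ\Psi_{y_1},\qquad\mathsf U(\varphi)=\mathsf M\,\Phi(\mathsf y_N)\cdots\Phi(\mathsf y_1).\tag{3.2}$$
Here $\Psi_y(z)=z+H'(y(z))v_y$, the $y_j$ are affine functions, and $\mathsf M$ implements the affine symplectic map $A$. Changes of triangulation are represented by operators of the same form. The operator $\mathsf U(\varphi)$ is defined up to a constant phase. We fix this phase and put $\mathsf U(\varphi^n)=\mathsf U(\varphi)^n$.

We need two facts about the length $\ell_\gamma$ of a closed geodesic [F].

* The function $2\cosh(\ell_\gamma/2)$ is the trace of a product of $i(\gamma,\tau)$ triangular $2\times2$ matrices, whose nonzero entries are of the form $e^{\pm x_e/2}$.
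* The points $x$ with $l=0$ parametrize the compactly supported measured laminations $\mathcal F_x$. Tropical mutations, in which $H'(x)$ is replaced by $\max(x,0)$, give the natural action on laminations. The tropical limit of $\ell_\gamma$ is $i(\gamma,\mathcal F_x)$.

Applying the first fact to high powers of $\gamma$ shows that $\ell_\gamma$ is Lipschitz in $x$ with constant $C\,i(\gamma,\tau)$. Counting monomials gives $|\ell_\gamma(x)-i(\gamma,\mathcal F_x)|\le C\,i(\gamma,\tau)$ for $l=0$. Both statements extend by continuity from curves to measured laminations.

### 3.2 Closed surfaces

Let the surface be closed, of genus at least $3$. To a marked pants decomposition $\sigma$ one associates the space $L^2(\mathbb R_+^d)$, with one variable $s_c$ and one density
$$\varpi(s_c)=4\sinh(2\pi bs_c)\sinh(2\pi s_c/b)$$
for each curve $c\in\sigma$. We multiply wave functions by $\prod_c\varpi(s_c)^{1/2}$ and extend them to functions on $\mathbb R^d$ which are odd in each variable. The Dehn twist along $c\in\sigma$ acts as $e^{\pm2\pi is_c^2}$, up to a phase.

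In this subsection, and wherever $s$ appears, canonical variables are normalized as in [NT], with $[\mathsf p,\mathsf q]=1/2\pi i$. This differs from Section 2 by a factor $2\pi b$.

Kashaev [Ka2] proved that $2\cosh2\pi b\mathsf p+e^{-2\pi b\mathsf q}$ is mapped to $2\cosh2\pi bs$ by a unitary operator $\mathsf S$ from $L^2(\mathbb R)$ onto the odd functions of $s$. Up to a constant, $\mathsf S^{-1}$ is the integral operator given by
$$K(s,p)=\varpi(s)^{1/2}e^{-\pi i(s^2+P^2)}e_b(P+s)\,e_b(P-s),\qquad P=p+c_b-i0,\tag{3.3}$$
where $\varpi^{1/2}$ is the odd branch.

We use the construction of [T05] in the normalization of [NT, TV]. It has the following properties.

**(T1)** Each elementary move takes place in a subsurface $Y$, which is a three-holed sphere, a four-holed sphere or a one-holed torus. The corresponding unitary operator acts only on the variables of the curves in $Y$, boundary curves included, and depends only on $Y$. These operators satisfy the relations of the Moore–Seiberg groupoid up to constant phases. This defines $\mathsf U(\varphi)$.

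**(T2)** Place punctures in a pair of pants outside $Y$. For each marked pants decomposition $\sigma$ of $Y$ there is a unitary operator $\mathsf C_\sigma$ on the Hilbert space of the punctured surface. It maps to functions of the $s_c$, $c\in\sigma$, and of further variables, and it turns the length operator of $c$ into $2\cosh2\pi bs_c$. For a move in $Y$, the operator $\mathsf C_{\sigma'}\mathsf C_\sigma^{-1}$ is the operator of (T1) tensored with the identity in the further variables.

**(T3)** The operator $\mathsf C_\sigma$ is a product of factors $\nu\,\mathsf S\,\mathsf C$, each of which diagonalizes one length operator [NT, Sections 4.2, 4.3, 7.3].

* $\mathsf C$ is a product of metaplectic operators and of operators $e_b(\mathsf y)^{\pm1}$, where $y$ is real and linear in the canonical variables and the $s$ introduced earlier. By the functional equation of $e_b$, it brings the length operator to the form $2\cosh2\pi b\mathsf p+e^{-2\pi b\mathsf q}$.
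* $\nu$ is a product of Gaussians and of half-integer powers of $e_b$, evaluated on real linear forms in the $s$. It is even in the new variable.
* The whole factor is even in the variables $s$ introduced earlier [NT, Proposition 1].

The bound on the genus guarantees that there is a pair of pants outside $Y$.

## 4 Localized operators

Suppose that wave functions are required to be odd in some variables $s_c$, with conjugate variables $k_c$. We then replace $g_z$ by its projection to these functions, and we replace $\mathbb R^{2d}$ by its quotient $Z$ under the sign changes $(s_c,k_c)\mapsto(-s_c,-k_c)$. The resolution of the identity (2.2) remains valid. If there are no such variables, $Z=\mathbb R^{2d}$. Let $|z|$ be the distance from the origin, and let $\rho=\min(\mathrm{dist},\mathrm{dist}^2)$.

We say that a bounded operator $\mathsf V$ is *localized along* a bi-Lipschitz homeomorphism $\chi$ if
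$$|\langle g_w,\mathsf Vg_z\rangle|\le Ce^{-\delta\rho(w,\chi z)/\hbar}.\tag{4.1}$$
The localization is *uniform* if $C$ and $\delta$ do not depend on $b$. For fixed $b$, the map $\chi$ may be replaced by any such map at bounded distance from it.

**Lemma 2.**

1. *Products of localized operators are localized along the composed maps, and adjoints along the inverse maps. Uniformity is preserved.*
2. *A metaplectic operator is uniformly localized along its affine map.*
3. *A unitary operator is localized along at most one map which is homogeneous of degree one.*

*Proof.* For 1, insert (2.2) and use
$$\rho(w,\chi_2\chi_1z)\le C\big(\rho(w,\chi_2u)+\rho(u,\chi_1z)\big),\qquad\int e^{-\delta\rho(u,z)/\hbar}du\le C.$$
For 2, covariance under $\mathsf W$ reduces the kernel to the overlap of two Gaussians. For 3, two such maps $\chi,\chi'$ give
$$\|g_z\|^2=\int|\langle g_w,\mathsf Vg_z\rangle|^2dw\le Ce^{-\delta\,\mathrm{dist}(\chi z,\chi'z)}.$$
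Along a generic ray the left side is bounded below, so $\chi=\chi'$ on that ray. Continuity gives $\chi=\chi'$ everywhere. $\square$

**Lemma 3.** *Let $E$ be holomorphic for $|\operatorname{Im}u|\le\eta$, and let $y$ be affine.*

1. *Suppose $|E(x+it)|\le Ce^{(Ct^2-t\,h(x))/\hbar}$ with $h$ real and Lipschitz. Then $E(\mathsf y)$ is localized along $z\mapsto z+h(y(z))v_y$, with constants depending only on $\eta$, $C$, $y$ and the Lipschitz constant.*
2. *Suppose $\hbar$ is fixed and $|E(x+it)|\le Ce^{-\delta|x|}$. Then the kernel of $E(\mathsf y)$ is at most $C'e^{-\delta'(|y(z)|+|w-z|)}$.*

The proof is given in Appendix A.2.

The function $H''$ is bounded on closed substrips of $|\operatorname{Im}u|<\pi$. By Lemma 1, the first part of Lemma 3 therefore applies to every real power $\Phi^\alpha$, with $h=\alpha H'$. Together with (3.2) this proves:

**Proposition 1.** *For a surface with holes, $\mathsf U(\varphi)$ is uniformly localized along the action of $\varphi$ on Teichmüller space. The operators which change the triangulation are uniformly localized along the changes of coordinates.*

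## 5 Characters and resonances

### 5.1 Statement of the results

Let $\mathcal D$ be the space of vectors $f$ such that $|\langle g_z,f\rangle|\le Ce^{-\delta|z|}$ for some $C,\delta>0$. It is dense, and it is preserved by localized operators.

**Theorem 1.** *Let $\varphi$ be a pseudo-Anosov class of a surface with holes, or of a closed surface of genus at least $3$.*

*(a) The integral*
$$\Theta(\varphi):=\int\langle g_z,\mathsf U(\varphi)g_z\rangle\,dz$$
*converges absolutely. Up to the phase in $\mathsf U(\varphi)$, it depends only on the conjugacy class of $\varphi$, and not on the triangulation, the pants decomposition or the Darboux coordinates.*

*(b) There is a unique multiset of numbers $\lambda_j$, with $0<|\lambda_j|\le1$ and $\sum_j|\lambda_j|<\infty$, such that*
$$\Theta(\varphi^n)=\sum_j\lambda_j^n\qquad\text{for all }n\ge1.$$

*(c) Let $f,f'\in\mathcal D$, and let $r>0$ differ from all $|\lambda_j|$. Then there are polynomials $P_j$ such that*
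$$\langle f,\mathsf U(\varphi)^nf'\rangle=\sum_{|\lambda_j|>r}P_j(n)\lambda_j^n+O(r^n).$$
*Each $\lambda_j$ occurs for some choice of $f,f'$.*

The $\lambda_j$ are the *resonances* of $\varphi$. Note that $\Theta(\varphi)$ is the limit of the ordinary traces of $\mathsf U(\varphi)\int_{|z|\le R}|g_z\rangle\langle g_z|dz$ as $R\to\infty$.

**Theorem 2.** *For every pseudo-Anosov class of a surface with holes there are $C,c>0$ such that $|\Theta(\varphi)|$ and all $|\lambda_j|$ are at most $Ce^{-c/b^2}$.*

### 5.2 The change of norm

**Proposition 2.** *Let $\mathsf U$ be unitary and localized along $\chi$. Suppose that there are a Lipschitz function $m$ on $Z$ and a number $\kappa\in\mathbb R$ with*
$$m(\chi z)\le m(z)-\kappa-|z|.\tag{5.1}$$
*Then the integral $\Theta$ converges absolutely for $\mathsf U$, and statements (b) and (c) hold. Conjugation by a localized unitary operator does not change $\Theta$. If the localization is uniform and $\kappa>0$, the bounds of Theorem 2 hold.*

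*Proof.* For an operator $\mathsf V$ and $t>0$, let $\mathsf V_t$ be the integral operator on $L^2(dz)$ defined by
$$\mathsf V_t(w,z)=e^{tm(w)/\hbar}\langle g_w,\mathsf Vg_z\rangle e^{-tm(z)/\hbar}.$$
By (2.2) we have $(\mathsf V\mathsf V')_t=\mathsf V_t\mathsf V'_t$ for the operators considered below.

Let $L$ be the Lipschitz constant of $m$. If $tL\le\delta/2$, then $tL\,\mathrm{dist}\le\frac\delta2\rho+at^2$ with $a=L^2/2\delta$. Combining this with (4.1) and (5.1) gives
$$|\mathsf U_t(w,z)|\le C\exp\frac1\hbar\Big(at^2-t\kappa-t|z|-\frac\delta2\rho(w,\chi z)\Big).\tag{5.2}$$
Setting $w=z$ shows that $\Theta$ converges absolutely.

For small $\varepsilon>0$, the functions $1_t(w,z)e^{-\varepsilon|z|}$ and $e^{\varepsilon|w|}\mathsf U_t(w,z)$ are square integrable. Thus $\mathsf U_t=1_t\mathsf U_t$ is a product of two Hilbert–Schmidt operators. It is trace class, and
$$\operatorname{Tr}\mathsf U_t^n=\int\langle g_z,\mathsf U^ng_z\rangle\,dz .$$
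Let $\lambda_j$ be its nonzero eigenvalues. Lidskii's theorem gives the formula in (b). A summable multiset of nonzero numbers is determined by its power sums for large $n$. Hence the $\lambda_j$ are unique, and they do not depend on $t$ or $m$.

For $f,f'\in\mathcal D$ and $t$ small enough, the functions $e^{-tm(z)/\hbar}\langle g_z,f\rangle$ and $e^{tm(z)/\hbar}\langle g_z,f'\rangle$ lie in $L^2$. The matrix element of $\mathsf U_t^n$ between them is $\langle f,\mathsf U^nf'\rangle$. The expansion in (c) is now the spectral decomposition of the compact operator $\mathsf U_t$.

Suppose that the term belonging to $\lambda_j$ vanished for all $f=g_w$ and $f'=g_z$. Since $\mathsf U_t=1_t\mathsf U_t1_t$, the corresponding spectral part of $\mathsf U_t$ would have zero integral kernel, which is impossible. So each $\lambda_j$ occurs. Matrix elements of $\mathsf U^n$ are bounded, and therefore $|\lambda_j|\le1$.

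Next let $\mathsf V$ be unitary and localized along $\psi$. A multiple of $m\circ\psi^{-1}$ satisfies (5.1) for $\psi\chi\psi^{-1}$, with a different $\kappa$. Use the weight $m\circ\psi^{-1}$ on the target of $\mathsf V$. Schur's test shows that $\mathsf V_t$ and $(\mathsf V^{-1})_t$ are bounded for small $t$. Cyclicity of the trace gives $\operatorname{Tr}(\mathsf V\mathsf U\mathsf V^{-1})_t=\operatorname{Tr}\mathsf U_t$.

Finally, in the uniform case with $\kappa>0$, fix $t\le\kappa/2a$. Schur's test and (5.2) bound both $\|\mathsf U_t\|$ and $|\Theta|$ by $Ce^{-t\kappa/2\hbar}$. $\square$

### 5.3 Proof of Theorems 1 and 2 for surfaces with holes

Let $\mathcal F_\pm$ be the invariant measured laminations of $\varphi$, and let $\Lambda>1$ be its stretch factor. Label them so that their lengths satisfy $\ell_\pm(\varphi z)=\Lambda^{\pm1}\ell_\pm(z)$.

A nonzero measured lamination has positive intersection with at least one of $\mathcal F_\pm$ [FLP]. By Section 3.1 the functions $\ell_\pm$ are Lipschitz, and $\ell_++\ell_-\ge c|z|-C$. Since $\ell_++\ell_-$ is also continuous and positive, it is at least $c(1+|z|)$.

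Applying $\varphi$ changes $\ell_--\ell_+$ by
$$-(1-\Lambda^{-1})\,\ell_--(\Lambda-1)\,\ell_+ .$$
A large multiple of $\ell_--\ell_+$ therefore satisfies (5.1) with $\kappa=1$. Both theorems follow from Propositions 1 and 2. $\square$

## 6 Closed surfaces

In this section $b$ is fixed, and all maps along which operators are localized are taken to be homogeneous. For example, $e_b(\mathsf y)$ is localized along a tropical mutation.

### 6.1 The spectral transformation

Let $k$ be conjugate to $s$, so that $e^{-2\pi iks}$ has momentum $k$.

**Lemma 4.** *The operator $\mathsf S^{-1}$ is localized along the piecewise linear homeomorphism $\mathbb R^2/\pm\to\mathbb R^2$ which is given for $s\ge0$ by*
$$p=\max(-s,\min(k,s)),\qquad q=-s+\max(|k|-s,0).\tag{6.1}$$
*In particular, $|s|=\max(|p|,-q)$.*

The proof is given in Appendix A.3.

### 6.2 The action on phase space

**Proposition 3.** *The operators of all elementary moves are localized. They define an action of the mapping class group on $Z=(\mathbb R^2/\pm)^d$, along which the operators $\mathsf U(\varphi)$ are localized. There is a continuous, homogeneous and equivariant map $z\mapsto\mathcal F_z$ from $Z$ to the measured laminations, with $\mathcal F_z\neq0$ for $z\neq0$.*

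*Proof.* **First step: the punctured surface.** Consider a factor $\nu\,\mathsf S\,\mathsf C$ in (T3), and let the earlier variables $s$ range over all of $\mathbb R$. The factor is localized, by Lemmas 2, 3 and 4. It commutes with the sign changes of these variables. By Lemma 2(3) so does its map, which thus descends to the quotient. Hence $\mathsf C_\sigma$ is localized along a map $\chi_\sigma$ defined on the space of measured laminations of the punctured surface.

Conjugation by $\mathsf C$ acts on exponentials through subtraction-free quantum mutations. The identity which brings the length operator to standard form therefore holds for the classical mutations, and hence for the tropical ones. The tropical limit of the standard form is $\max(|p|,-q)$, and that of the length is the intersection number. Lemma 4 now gives
$$|s_c(\chi_\sigma\mathcal F)|=c_0\,i(c,\mathcal F)\qquad(c\in\sigma),\tag{6.2}$$
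with a constant $c_0>0$ independent of $c$.

**Second step: the moves.** By (T2), a move $\mathsf V$ satisfies $\mathsf V\otimes1=\mathsf C_{\sigma'}\mathsf C_\sigma^{-1}$, and this operator is localized along $\chi_{\sigma'}\chi_\sigma^{-1}$. Its kernel is the product of the kernels of $\mathsf V$ and of $1$. The argument of Lemma 2(3) shows that $\chi_{\sigma'}\chi_\sigma^{-1}$ fixes the further variables and that its other components do not depend on them. So $\mathsf V$ is localized along these components.

By (T1) and Lemma 2(3), the resulting maps satisfy the Moore–Seiberg relations exactly. They are the transition maps between copies of $Z$ attached to the marked pants decompositions of the closed surface. This defines the action.

**Third step: the laminations.** For a curve $c$, put $f_z(c)=|s_c(z)|/c_0$, computed in any decomposition containing $c$. This is well defined: any two such decompositions are connected by moves which keep $c$, and these moves preserve $|s_c|$ by (6.2).

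Let $Y$ be an incompressible four-holed sphere or one-holed torus. By (6.2), the restriction of $f_z$ to the curves in $Y$ is the intersection function of a measured lamination. Luo's theorem [Lu] states that a function on simple closed curves with this property for all such $Y$ is the intersection function of a measured lamination on the whole surface. Call this lamination $\mathcal F_z$. Continuity, homogeneity and equivariance follow from the definition.

If some $s_c(z)$ is nonzero, then $\mathcal F_z\ne0$. Otherwise write $z=(0,k)$ with $k\neq0$. Let $T$ be the product of the Dehn twists along $\sigma$, and let $z'=(k/2,0)$. The map $T^n$ adds $\pm2ns_c$ to $k_c$, so $T^nz'/n\to z$ in $Z$. Therefore
$$\mathcal F_z=\lim_{n\to\infty}\frac1nT^n\mathcal F_{z'}=\sum_{c\in\sigma}i(c,\mathcal F_{z'})\,c\neq0.\qquad\square$$

### 6.3 Proof of Theorem 1 for closed surfaces

The functions $I_\pm(z)=i(\mathcal F_\pm,\mathcal F_z)$ are continuous and homogeneous. By Proposition 3 their sum is comparable to $|z|$. They satisfy $I_\pm(\varphi z)=\Lambda^{\pm1}I_\pm(z)$, so
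$$|\varphi^nz|+|\varphi^{-n}z|\ge c\,\Lambda^n|z| .$$
Fix $n$ with $c\Lambda^n\ge3$, and define the Lipschitz function
$$m(z)=\sum_{j=1}^n|\varphi^{-j}z|-\sum_{j=0}^{n-1}|\varphi^jz| .$$
Then
$$m(\varphi z)-m(z)=2|z|-|\varphi^nz|-|\varphi^{-n}z|\le-|z| .$$
The theorem follows from Propositions 2 and 3. $\square$

## 7 Relation between the resonances and hyperbolic geometry

### 7.1 Geometric layered triangulations

Let $l=0$, so that $A$ and the $y_j$ in (3.2) are linear. A sequence of flips representing $\varphi$ defines a layered ideal triangulation of $M_\varphi$, with one tetrahedron for each flip. It is called *geometric* if the complete hyperbolic metric makes all tetrahedra positively oriented. Such a sequence exists, for instance, for every pseudo-Anosov class of the once-punctured torus [Gu].

In the geometric case the layers are pleated surfaces, and their complex shear coordinates obey (3.1); compare [NTY]. The imaginary part of $x_e$ is $\pi$ minus the dihedral angle on the side towards which the layers move. The tetrahedron attached at an edge with coordinate $u$ has the shape parameters $-e^{-u}$, $e^u/(1+e^u)$ and $1+e^u$. Completeness gives $l=0$.

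Passing to the mirror image if necessary, we obtain points $z_0,\dots,z_N\in\mathbb C^{2d}$ with
$$z_j=z_{j-1}+a_jv_j,\qquad u_j=y_j(z_{j-1}),\qquad Az_N=z_0,\tag{7.1}$$
where $v_j=v_{y_j}$, $a_j=H'(u_j)$ and $0<\operatorname{Im}a_j<\operatorname{Im}u_j<\pi$. Let $\mathcal L$ be the differential at $z_0$ of the complexified map (3.2), and put
$$S=\sum_{j=1}^N\Big(H(u_j)-\tfrac12u_ja_j\Big).$$

**Theorem 3.** *Assume that $M_\varphi$ has a geometric layered triangulation. Then $\operatorname{Im}S=\mathrm{Vol}(M_\varphi)$, and $\mathcal L$ has eigenvalues $\mu_1^{\pm1},\dots,\mu_d^{\pm1}$ with $|\mu_i|<1$. Take $\mathsf M$ in the metaplectic group. As $b\to0$, the numbers $e^{-iS/\hbar}\lambda_j$ converge, with multiplicities, to*
$$\prod_{i=1}^d\mu_i^{\,n_i+\frac12},\qquad(n_1,\dots,n_d)\in\mathbb Z_{\ge0}^d,$$
*for a fixed choice of the square roots. Moreover,*
$$\Theta(\varphi)=e^{iS/\hbar}\Big(\prod_{i=1}^d\frac{\mu_i^{1/2}}{1-\mu_i}+o(1)\Big).$$
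*In particular, $2\pi b^2\log|\Theta(\varphi)|$ and $2\pi b^2\log\max_j|\lambda_j|$ both tend to $-\mathrm{Vol}(M_\varphi)$.*

The absence of unimodular multipliers is known [Kap]. It also comes out of the proof below.

Since $\varphi$ is pseudo-Anosov, there is a number $n_0$ such that every edge of $\tau$ is flipped within $n_0$ periods. When an edge is first flipped, the linear part of (3.1) has changed its coordinate only by a combination of coordinates flipped earlier. Consequently:

> The linear forms $y_j\circ A^n$, with $1\le j\le N$ and $0\le n<n_0$, span the dual of $\mathbb R^{2d}$. $\qquad$ (7.2)

### 7.2 The volume

The Bloch–Wigner function satisfies $D(-e^u)=-\operatorname{Im}H(u)+\operatorname{Re}u\,\operatorname{Im}H'(u)$, and $-D(-e^{u_j})$ is the volume of the $j$-th tetrahedron. Hence
$$\operatorname{Im}S=\mathrm{Vol}(M_\varphi)-\tfrac12\sum_j\operatorname{Im}(u_j\bar a_j).$$
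By (7.1),
$$\omega(z_j,\bar z_j)-\omega(z_{j-1},\bar z_{j-1})=-2i\operatorname{Im}(u_j\bar a_j).$$
These differences add up to zero, because $A$ is real and symplectic. Thus $\operatorname{Im}S=\mathrm{Vol}(M_\varphi)$.

### 7.3 Translation to the complex fixed point

For $\zeta\in\mathbb C$ put $z_j(\zeta)=\operatorname{Re}z_j+\zeta\operatorname{Im}z_j$, and define $u_j(\zeta)$ and $a_j(\zeta)$ in the same way. The linear relations (7.1) hold for every $\zeta$. Define
$$\mathsf R(\zeta)=e^{-\frac i{2\hbar}\sum_ja_j(\zeta)u_j(\zeta)}\;\mathsf M\,E_N(\mathsf y_N)\cdots E_1(\mathsf y_1),\qquad E_j(x)=\Phi(u_j(\zeta)+x)\,e^{-ia_j(\zeta)x/\hbar}.$$
For real $\zeta$, repeated use of (2.1) gives
$$\mathsf R(\zeta)=\mathsf W(z_0(\zeta))^{-1}\,\mathsf U(\varphi)\,\mathsf W(z_0(\zeta)).\tag{7.3}$$

**Proposition 4.** *The operator $\mathsf R(i)^{n_0}$ is trace class, and the nonzero eigenvalues of $\mathsf R(i)$ are the resonances of $\varphi$.*

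*Proof.* Fix $b$. For $0<\operatorname{Im}\zeta<1+\varepsilon$ we have $0<\operatorname{Im}a_j(\zeta)<\operatorname{Im}u_j(\zeta)<\pi$. By Lemma 1, each $E_j$ then decays exponentially in a thin strip around the real axis.

Apply Lemma 3(2) to the factors of $\mathsf R(\zeta)^n$, with $n\ge n_0$, and compose the kernels. By (7.2), the sum of the exponents is a norm on the space of all initial, intermediate and final points. Integrating over the intermediate points gives
$$|\langle g_w,\mathsf R(\zeta)^ng_z\rangle|\le Ce^{-\delta(|z|+|w|)},\tag{7.4}$$
locally uniformly in $\zeta$.

Let $\mathsf N$ be the harmonic oscillator Hamiltonian. If an operator $\mathsf V$ obeys (7.4), then $\mathsf N^p\mathsf V$ is Hilbert–Schmidt for every $p$. Its singular values therefore decay faster than any power, with bounds depending only on $C$ and $\delta$. In particular $\mathsf R(\zeta)^n$ is trace class, and its trace is holomorphic in $\zeta$.

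The family $\mathsf R(\zeta)$ is locally bounded and strongly continuous up to the real axis. For real $r$, (7.3) and analytic continuation show that $\mathsf R(\zeta+r)$ is conjugate to $\mathsf R(\zeta)$ by $\mathsf W(r\operatorname{Im}z_0)$. So $\operatorname{Tr}\mathsf R(\zeta)^n$ is constant.

It remains to let $\zeta\to0$ along the imaginary axis. Since $0\le\operatorname{Im}a_j(\zeta)\le\operatorname{Im}u_j(\zeta)$, the functions $E_j$ satisfy the hypothesis of Lemma 3(1) with $h=H'$, and with constants independent of $\zeta$. Thus $\mathsf R(\zeta)^n$ is localized along $\varphi^n$, again with constants independent of $\zeta$. By (5.1) we have $|\varphi^nz-z|\ge c|z|$. Dominated convergence, (7.3) and Proposition 2 now give
$$\operatorname{Tr}\mathsf R(i)^n=\int\langle g_z,\mathsf R(0)^ng_z\rangle\,dz=\Theta(\varphi^n)\qquad(n\ge n_0).$$
These power sums determine the nonzero eigenvalues. $\square$

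### 7.4 The classical limit

Rescale $\mathsf z$ by $\sqrt\hbar$, so that $[\mathsf q,\mathsf p]=i$. The operator $e^{-iS/\hbar}\mathsf R(i)$ becomes
$$\mathsf G_b=\mathsf M\,f_N(\mathsf y_N)\cdots f_1(\mathsf y_1),\qquad f_j(x)=\Phi(u_j+\sqrt\hbar\,x)\,e^{-\frac i\hbar\left(H(u_j)+a_j\sqrt\hbar\,x\right)} .$$
By Lemma 1, $f_j(x)$ tends to $e^{\frac i2H''(u_j)x^2}$. Hence $\mathsf G_b$ converges strongly to the corresponding product $\mathsf G$ of Gaussian operators.

We have $\operatorname{Im}H''(u)>0$ for $0<\operatorname{Im}u<\pi$. The function
$$x\mapsto\operatorname{Re}\,i\big(H(u_j+x)-H(u_j)-a_jx\big)$$
is therefore strictly concave on $\mathbb R$, with maximum $0$ at $x=0$. It is at most $-c\min(|x|,x^2)$. Since $H''$ is bounded, it follows that $|f_j(x+it)|\le Ce^{-\delta|x|}$ in a thin strip, uniformly in $b$.

As in Proposition 4, the operators $\mathsf G_b^n$ with $n\ge n_0$ obey (7.4), now uniformly in $b$. This has two consequences. First, $\operatorname{Tr}\mathsf G_b^n\to\operatorname{Tr}\mathsf G^n$ for $n\ge n_0$. Second, by Weyl's inequalities, the eigenvalues of $\mathsf G_b$ decay faster than any power, uniformly in $b$. Every limit of these eigenvalue sequences thus has the same power sums as the spectrum of $\mathsf G$ for $n\ge n_0$, and so coincides with it. The uniform decay also gives convergence of the sums of the eigenvalues.

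It remains to find the spectrum of $\mathsf G$, which belongs to the oscillator semigroup [Ho]. The linear map $\mathcal L$ is the composition of $A$ with the maps $z\mapsto z+H''(u_j)y_j(z)v_j$, and
$$\mathsf G\,\omega(v,\mathsf z)=\omega(\mathcal Lv,\mathsf z)\,\mathsf G .\tag{7.5}$$
The $j$-th map increases the Hermitian form $\operatorname{Im}(p\cdot\bar q)$ by $\operatorname{Im}H''(u_j)\,|y_j(z)|^2$. By (7.2), $\mathcal L^{n_0}$ increases this form strictly. Hence $\mathcal L$ has no unimodular eigenvalue, and the form is positive on the expanding subspace $V_+$, which is Lagrangian.

It follows that the operators $\omega(v,\mathsf z)$, $v\in V_+$, annihilate a normalizable Gaussian $\gamma$, unique up to a factor. By (7.5), $\gamma$ is an eigenvector of $\mathsf G$. Each factor of $\mathsf G$ multiplies the amplitude of a Gaussian by the inverse square root of the Jacobian, in the coordinates $q$, of the map between the corresponding Lagrangian planes. The eigenvalue of $\gamma$ is therefore
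$$\det(\mathcal L|_{V_+})^{-1/2}=\prod_i\mu_i^{1/2}.$$

Now apply to $\gamma$ the polynomials in $\omega(v,\mathsf z)$, with $v$ in the contracting subspace. Those of bounded degree span finite-dimensional invariant subspaces, whose union is dense. By (7.5) the eigenvalues on these subspaces are $\prod_i\mu_i^{n_i+1/2}$. As $\mathsf G^{n_0}$ is compact, there are no other nonzero eigenvalues. Together with Proposition 4 and Theorem 1(b), this proves Theorem 3. $\square$

## A Proofs of some technical results

### A.1 Proof of Lemma 1

Substitute $w=bv$ in the definition of $e_b$. If $\sinh(b^2v)$ is replaced by $b^2v$, summing residues gives $iH(u)/\hbar$. The remainder is
$$\frac14\int_{\mathbb R+i0}\frac{e^{-iuv/\pi}}{v\sinh v}\Big(\frac1{\sinh(b^2v)}-\frac1{b^2v}\Big)dv .$$
For $|\operatorname{Im}v|\le1$ the bracket is $O(b^2|v|)$. If $\operatorname{Re}u\le0$, move the contour to $\operatorname{Im}v=1$. If $\operatorname{Re}u>0$, move it to $\operatorname{Im}v=-1$; the residue at $v=0$ is $O(b^2)$ and does not depend on $u$. On the new contour the integrand is $O(b^2e^{-(1-\theta/\pi)|\operatorname{Re}v|})$. $\square$

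### A.2 Proof of Lemma 3

By Lemma 2 we may assume that $y=q_1$. The other variables contribute Gaussian factors, so we take $d=1$. With $x_0=(q_w+q_z)/2$,
$$|\langle g_w,E(\mathsf q)g_z\rangle|=\frac{e^{-(q_w-q_z)^2/4\hbar}}{\sqrt{\pi\hbar}}\,\Big|\int E(x)\,e^{-(x-x_0)^2/\hbar-i(p_w-p_z)x/\hbar}\,dx\Big| .$$
Move the contour to $\mathbb R+it$, with $|t|\le\eta$.

In case 1, the Lipschitz bound on $h$ shows that the integral is at most $C\sqrt\hbar\,e^{(C't^2+t\xi)/\hbar}$, where $\xi=p_w-p_z-h(x_0)$. The choice $t=-\operatorname{sgn}(\xi)\min(\eta,|\xi|/2C')$ gives the factor $e^{-\delta\min(|\xi|,\xi^2)/\hbar}$. Together with the Gaussian prefactor this proves (4.1).

In case 2, take $t=-\eta\operatorname{sgn}(p_w-p_z)$. The integral is then at most $Ce^{-\delta|x_0|-\eta|p_w-p_z|/\hbar}$. $\square$

### A.3 Proof of Lemma 4

We say that a distribution $f$ is *concentrated near* a set if its pairing with coherent states decays exponentially with the distance from that set. Here a coherent state at $(x_0,\xi)$ has the phase $e^{2\pi i\xi x}$. We must show that $K$ is concentrated near the graph of (6.1), where $k$ is the frequency in $s$ and $-q$ is the frequency in $p$. Since $K$ is odd in $s$, it suffices to consider coherent states centred at $s_0\ge0$.

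Put $u=p+s$ and $v=p-s$, and let
$$f_1(u)=e^{\pi Qu}e_b(u+c_b-i0),\qquad f_2(v)=e_b(v+c_b-i0).$$
In a thin strip, each of these functions has only one pole, which is simple and lies at $0$. The function $f_1$ decays exponentially on the left and is asymptotic to a multiple of $e^{\pi iu^2}$ on the right. The function $f_2$ tends to $1$ on the left and decays exponentially on the right.

For small $\varepsilon>0$ we have $1-e^{-2\varepsilon s}=(1-e^{\varepsilon v})+e^{\varepsilon v}(1-e^{-\varepsilon u})$. Up to a constant, (3.3) can therefore be written as
$$K=e^{-\pi i(s^2+p^2)}\,a(s)\,\Big[f_1(u)\cdot(1-e^{\varepsilon v})f_2(v)+(1-e^{-\varepsilon u})f_1(u)\cdot e^{\varepsilon v}f_2(v)\Big],$$
where
$$a(s)=\frac{\varpi(s)^{1/2}e^{-\pi Qs}}{1-e^{-2\varepsilon s}} .$$
The zero of $\varpi^{1/2}$ at $s=0$ makes $a$ holomorphic in a thin strip. Each term in the bracket has only one of the two poles.

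Shift the contour as in Appendix A.2. A downward shift meets no pole. An upward shift, which is needed when $\xi$ lies below the local frequency, may pick up a residue of size $O(e^{-cx_0^2})$. This gives the following sets.

| Function | Concentrated near |
|---|---|
| $f_1(u)$ | $\{u\ge0,\ \xi_u=u\}\cup\{u=0,\ \xi_u\le0\}$ |
| $(1-e^{\varepsilon v})f_2(v)$ | $\{v\le0,\ \xi_v=0\}$ |
| $(1-e^{-\varepsilon u})f_1(u)$ | $\{u\ge0,\ \xi_u=u\}$ |
| $e^{\varepsilon v}f_2(v)$ | $\{v=0,\ \xi_v\le0\}$ |

The Gaussian prefactor is metaplectic. Including it, the frequencies are $-q=\xi_u+\xi_v-p$ and $k=\xi_u-\xi_v-s$. The two products in the bracket are thus concentrated near the union of the following three sets, in which $s\ge0$ and $r\ge0$:
$$\{|p|\le s,\ k=p,\ q=-s\},\qquad\{p=\pm s,\ k=\pm(s+r),\ q=-s+r\}.$$
This union is the graph of (6.1).

Finally, $a$ is bounded in the strip for $\operatorname{Re}s\ge0$, and it grows at most exponentially for $\operatorname{Re}s<0$. The same contour shift shows that the product of $a$ with a coherent state centred at $s_0\ge0$ is concentrated near the centre of that state, uniformly in the centre. The factor $a$ therefore does not affect the estimate.

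The map (6.1) identifies $(0,k)$ with $(0,-k)$, and it is a bijection from $\mathbb R^2/\pm$ onto $\mathbb R^2$. It is linear and nondegenerate on each of three sectors, so it is bi-Lipschitz. $\square$
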